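\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{thm}
\newcommand{\newpara}{\medskip\noindent\refstepcounter{thm}{\bf(\thethm)\;}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\vp}{\varphi}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Coker}{\mathrm{Coker}}
\newcommand{\car}{\mathrm{char}}
\newcommand{\et}{\text{\'et}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
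\newcommand{\sC}{\mathscr C}
\newcommand{\sD}{\mathscr D}
\newcommand{\sS}{\mathsf S}
\newcommand{\lra}{\longrightarrow}

\begin{document}
\title{\textbf{The Sharp Dimension Bound for Unramified Cohomology of Quadrics}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be the smooth projective quadric of an anisotropic form $\vp$ over a field $F$ of any characteristic, including 2. For every $n\ge 3$, we show that the unramified cohomology of $X$ in degree $n$ with coefficients $\Q_2/\Z_2(n-1)$ comes from $F$ if $\dim\vp>3\cdot 2^{n-2}$. In dimension $3\cdot2^{n-2}$ this fails exactly for the forms in $I_q^{n-1}(F)$. More generally, whenever $\dim\vp>2^{n-1}$, we compute the kernel and cokernel of the restriction map from the rational cycles on $X^2$ and $X^3$. In characteristic 2, the degrees $n\le 3$ were treated by Hu and Sun.
\end{abstract}

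\noindent{\bf MSC classification 2020:} 11E04, 14C25, 14F42, 19E15

\section{Introduction}

Consider a smooth proper connected variety $X$ over a field $F$. Write $\Z/2^r(i)$ for $\mu_{2^r}^{\otimes i}$ if $\car(F)\ne2$, and for $W_r\Omega^i_{\log}[-i]$ if $\car(F)=2$. The global sections of the Zariski sheaf attached to $U\mapsto H^n_{\et}(U,\Z/2^r(n-1))$ form the unramified cohomology of $X$, a stable birational invariant. Pullback from $F$ and passage to the limit over $r$ give maps
\[
\begin{split}
\eta^n_r&:H^n\bigl(F,\Z/2^r(n-1)\bigr)\lra H^n_{nr}\bigl(X,\Z/2^r(n-1)\bigr),\\
\eta^n_\infty&:H^n\bigl(F,\Q_2/\Z_2(n-1)\bigr)\lra H^n_{nr}\bigl(X,\Q_2/\Z_2(n-1)\bigr).
\end{split}
\]

Let $X$ be the quadric of a nondegenerate form $\vp$. These maps are bijective when $\vp$ is isotropic, so we take $\vp$ anisotropic. In characteristic $\ne2$, their kernels and cokernels were found for $n\le3$ by Kahn, Rost and Sujatha \cite{Kah,KRS}. Degree 4 is the subject of \cite{KRS,KS00,KS01,Izh}, partly in characteristic 0 only. In characteristic 2, Hu and Sun \cite{HS} settled the degrees $n\le3$.

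These works exhibit a threshold. The map $\eta^3_\infty$ is onto for $\dim\vp>6$, but not for Albert forms. In characteristic $\ne2$, the map $\eta^4_\infty$ is onto for $\dim\vp>12$ \cite{KRS}, and Izhboldin \cite{Izh} found that 12-dimensional forms in $I^3$ give exceptions. For $n\ge5$, the published results on the cokernel known to us concern special quadrics, such as Pfister quadrics \cite{KS00}. Our first theorem locates the threshold in every degree and every characteristic, and identifies the forms at which it is attained.

\begin{thm}[See \ref{vanish} and \ref{albert}]\label{A}
Let $F$ be any field and let $n\ge3$. Let $X$ be the quadric of an anisotropic nondegenerate form $\vp$ over $F$ with $\dim\vp\ge3\cdot2^{n-2}$. Then
\[
\Coker(\eta^n_\infty)\cong
\begin{cases}
\Z/2&\text{if }\dim\vp=3\cdot2^{n-2}\text{ and }\vp\in I^{n-1}_q(F),\\
0&\text{otherwise.}
\end{cases}
\]
\end{thm}

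The first case occurs for all $n$ and in all characteristics: multiply a generic Albert form by a generic bilinear $(n-3)$-fold Pfister form.

We deduce Theorem \ref{A} from a formula valid whenever $\dim\vp>2^{n-1}$. Let $\Ch$ denote Chow groups modulo 2, and let $\ov X$ be $X$ over a separable closure. A class in $\Ch(\ov X^m)$ is \emph{rational} if it comes from $\Ch(X^m)$. Let $h$ and $\ell_i$ be the classes of a hyperplane section and of an $i$-dimensional linear subspace of $\ov X$. Put $e=\dim\vp-2^{n-1}-1$ and
\[
\sigma_i=h^i\times\ell_{e+i}+\ell_{e+i}\times h^i\in\Ch(\ov X^2),\qquad 0\le i\le\tfrac12\dim X-e.
\]
Let $V$ be the span of the $\sigma_i$. If $\dim\vp>2^n$ there are no such classes, and we set $\sigma_0=0$. Writing $z_{jk}$ for the pullback of $z$ along the projection $\ov X^3\to\ov X^2$ to the factors $j,k$, define
\[
\begin{split}
V'&=\{z\in V\mid z_{12}+z_{13}+z_{23}\text{ is rational}\},\\
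V''&=\{z\in V\mid z\text{ or }z+\sigma_0\text{ is rational}\}\subseteq V'.
\end{split}
\]

\begin{thm}[See \S\,\ref{sec6}]\label{B}
Let $F$ be any field and let $n\ge2$. Let $X$ be the quadric of an anisotropic nondegenerate form $\vp$ over $F$ with $\dim\vp>2^{n-1}$.
\begin{enumerate}
\item $\Coker(\eta^n_\infty)\cong V'/V''$. In particular, this group is finite.
\item $\Ker(\eta^n_\infty)\cong\Z/2$ if $\dim\vp\le2^n$ and $\sigma_0$ is rational, and then $\eta^n_\infty$ is onto. Otherwise $\eta^n_\infty$ is injective.
\item If $\car(F)=2$, then for every $r\ge1$,
\[
\Ker(\eta^n_r)=\Ker(\eta^n_\infty),\qquad\Coker(\eta^n_r)\cong\Ker(\eta^n_\infty)\oplus V'/V''.
\]
\end{enumerate}
\end{thm}

The substance of both theorems is the cokernel for $2^{n-1}<\dim\vp\le2^n$; the other assertions come out along the way. Below the threshold, the answer is given by cycles and not by a list of forms. We prove nothing for $\dim\vp\le2^{n-1}$, where the kernel can already be infinite for conics and $n=3$.

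The proof starts, as in \cite{KS00}, from the motivic cohomology of the \v Cech simplicial scheme of $X$. We move classes to weight $2^{n-1}-1$ by Milnor operations, which is Voevodsky's method \cite{Vo2}. In characteristic 0, the resulting link between $\Ker(\eta^n_\infty)$ and the Rost correspondence $\sigma_0$ goes back to Voevodsky, Rost \cite{Ros} and Izhboldin--Vishik \cite{IV}; see also \cite{Sem}. Our main step is to recognize the classes so obtained as the fixed points of an operator $\Phi$ built from a cup-$i$ square. This operator behaves like a Frobenius map: it is locally nilpotent on everything that rational cycles fail to detect. Its fixed points can therefore be computed on $\ov X^2$ and $\ov X^3$. Cycles like those defining $V'$ also appear in Karpenko's paper \cite{Kar}. In characteristic 2 we use the Steenrod operations of Annala and Elmanto \cite{AE}.

\medskip
\noindent{\bf Notation and conventions.} Unless stated otherwise, $F$ is arbitrary, $n\ge2$, and $X$ is the quadric of an anisotropic nondegenerate form $\vp$ with $\dim\vp>2^{n-1}$. We put
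\[
b=n-1,\qquad d=2^b-1,\qquad D=\dim X,\qquad\text{so that }e=D-d\ge0.
\]
Terminology for quadratic forms follows \cite{EKM}. In particular, $I^m_q(F)$ is generated by scalar multiples of quadratic $m$-fold Pfister forms, $i_W$ is the Witt index and $i_1$ is the first higher Witt index. A superscript $\Phi$ denotes the subgroup fixed by an endomorphism $\Phi$.

\section{Rational cycles on powers of a quadric}

\newpara\label{cycles} We use the following facts from \cite[\S\S\,68--72]{EKM}. The classes $h^i,\ell_i$ with $0\le i\le D/2$ are a basis of $\Ch(\ov X)$, and their external products are a basis of $\Ch(\ov X^m)$. We have $h\ell_i=\ell_{i-1}$, $h^i=0$ for $i>D/2$, and $\ell_i\ell_j=0$ unless $i=j=D/2$. For an extension $L/F$, the class $\ell_i$ is $L$-rational if and only if $i_W(\vp_L)>i$.

Sums of external products of powers of $h$ will be called \emph{elementary}; they are rational. Since $d\le D$ and $d$ is odd, a basis element of $\Ch^d(\ov X^m)$ has at most one factor $\ell_i$.

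\newpara\label{complex} Let $1\le w\le D$. Let $\delta:\Ch^w(\ov X^m)\to\Ch^w(\ov X^{m+1})$ be the sum of the pullbacks along the $m+1$ projections. The resulting complex, indexed by $m\ge0$, is exact because $\ov X$ has a point. The rational cycles form a subcomplex, whose cohomology at $X^m$ we denote by $A^m_w$.

Number the factors of $X^{m+1}$ by $0,\dots,m$, and indicate pullbacks by subscripts. Let $\int$ be multiplication by $h^{D-w}$ in the factor $0$, followed by pushforward to the other factors. For a rational cocycle $c$ on $\ov X^m$, put
\begin{equation}\label{formula}
\Phi(c)=\int c_{01}c_{12}\quad(m=2),\qquad
\Phi(c)=\int(c_{023}c_{012}+c_{013}c_{123})\quad(m=3).
\end{equation}
The integrands are Steenrod's cup-0 and cup-1 squares. These formulas induce endomorphisms of $A^2_w$ and $A^3_w$; see Lemma \ref{identify}.

\begin{prop}\label{compute}
\
\begin{enumerate}
\item If $w\ge D/2$ and $1\times\ell_{D-w}+\ell_{D-w}\times1$ is rational, then $(A^2_w)^\Phi\cong\Z/2$. Otherwise $A^2_w=0$.
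\item The map $z\mapsto\delta z$ induces an isomorphism $V'/V''\cong(A^3_d)^\Phi$.
\item If $\sigma_0$ is rational, then $V'=V''$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By exactness, $A^2_w$ is the group of $z\in\Ch^w(\ov X)$ with $\delta z$ rational, modulo rational classes. Its only possible nonzero element is represented by $\ell_{D-w}$, which is not rational. For $c=\delta\ell_{D-w}$ we have $\int c_{01}=1$, so $\Phi(c)=c$.

(2) After removing elementary terms, a class in $A^3_d$ is represented by $c=\delta z$ with
\[
z=\sum_i\bigl(a_i\,h^i\times\ell_{e+i}+a'_i\,\ell_{e+i}\times h^i\bigr).
\]
Put $u=\sum a_ia'_i\sigma_i$. We have $\deg(h^eh^i\ell_{e+j})=1$ exactly when $i=j$, and all powers of $h$ have degree 0. Also $h^e\ell_i\ell_j=0$, because $e>0$ or $D$ is odd. Hence, for distinct $j,k\ge1$,
\[
\int1=0,\qquad\int z_{0j}=a'_0,\qquad\int z_{0j}z_{0k}=u_{jk},\qquad\int z_{0j}^2=0.
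\]
It follows that $\int c_{013}=0$ and
\[
\Phi(c)=\int(z_{02}+z_{03})(z_{01}+z_{02})=u_{12}+u_{13}+u_{23}=\delta u.
\]
Thus $u\in V'$, and $u=z$ if $z\in V$. So $(A^3_d)^\Phi$ is the image of $V'$. An element of $V'$ maps to zero if and only if it is rational modulo $\delta\Ch^d(\ov X)$. This last group is spanned by $\sigma_0$ and an elementary class, so the kernel is $V''$.

(3) Since $\sigma_0\in V''$, it suffices to consider $z\in V'$ not involving $\sigma_0$, with $z\ne0$. The same degree computations give $\int(\sigma_0)_{01}(\delta z)_{012}=z$, so $z$ is rational.
\end{proof}

The next lemma is a variant of Rost's nilpotence theorem, and is proved by the same filtration argument.

\begin{lemma}\label{smash}
If $c\in\Ch(X^m)$ vanishes on $\ov X^m$, then some external power $c^{\times k}\in\Ch(X^{mk})$ is zero.
\end{lemma}
\begin{proof}
We allow $\vp$ to be any nondegenerate form, and induct on the dimension of its anisotropic part. Let $Y$ be the quadric of that part. The Chow motive of $X$ is a sum of Tate motives and a twist of the motive of $Y$. So the motive of $X^m$ is a sum of Tate motives and twists of the motives of $Y^j$, $j\ge1$. The class $c$ vanishes on the Tate summands. This settles the case $Y=\emptyset$.

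Otherwise, by induction, we may replace $c$ by a power and assume $c_{F(Y)}=0$. Then $c_{F(y)}=0$ for every point $y\in Y$: either $\dim Y=0$, or $Y_{F(y)}$ is a rational variety. Let $W$ be a variety, and let $C\subseteq Y\times W$ be an integral closed subscheme whose generic point lies over $y$. The class $[C]\times c\in\Ch(C\times X^m)$ vanishes on the fiber over $y$. By localization, it is represented by a cycle whose image in $Y$ has dimension less than $\dim\ov{\{y\}}$. Iterating gives $[Y]\times c^{\times k}=0$ for $k=\dim Y+1$.

Pulling back and multiplying, we get $c'\times c^{\times k}=0$ for all $c'\in\Ch(Y^j)$, $j\ge1$. Hence $c\times c^{\times k}=0$.
\end{proof}

\section{Steenrod operations in arbitrary characteristic}

\newpara\label{motivic} Let $H$ be the motivic cohomology spectrum with coefficients $\Z/2$. It is an $E_\infty$-ring, defined over any base and compatible with base change \cite{Spi}. By \emph{motives} we mean $H$-modules. The unit is $\one$, and $N\{w\}=N(w)[2w]$. We write $M(Y)$ for the motive of a smooth variety, and $\wt M(\cZ)$ and $\wt H^{a,w}(\cZ)$ for the reduced motive and cohomology of a pointed motivic space. For $Y$ smooth and projective, $M(Y)$ has dual $M(Y)\{-\dim Y\}$, and maps between such motives are correspondences modulo 2.

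For smooth $Y$ we have $H^{2w,w}(Y)=\Ch^w(Y)$, and $H^{a,w}(Y)=0$ unless $0\le a\le2w$. Also $H^{a,w}(F)=0$ for $a>w$. The vanishing for $a<0$ follows from \cite{Vo2} and \cite{GL}. Put
\[
J=\bigoplus_{w>0}H^{*,w}(F).
\]
If $\car(F)\ne2$, then $H^{*,*}(F)=(K^M_*(F)/2)[\tau]$ with $\tau\in H^{0,1}(F)$. The Bockstein $\beta$ sends $\tau$ to $\rho=\{-1\}$. If $\car(F)=2$, we set $\tau=\rho=0$.

\newpara\label{steenrod} There are stable operations $P^a$ and $Q_i$ on $H$, of bidegrees $(2a,a)$ and $(2^{i+1}-1,2^i-1)$, with $P^0=1$ and $P^a=0$ for $a<0$. They have the following properties, where $\equiv$ means equality modulo multiples of $\tau$ and $\rho$.
\begin{enumerate}
\item[(a)] $Q_0=\beta$, $Q_i^2=0$ and $Q_iQ_j=Q_jQ_i$.
\item[(b)] $P^aQ_i\equiv Q_iP^a+Q_{i+1}P^{a-2^i}$.
\item[(c)] $Q_i(xy)\equiv Q_i(x)y+xQ_i(y)$, with equality for $i=0$, and $P^a(xy)\equiv\sum_j P^j(x)P^{a-j}(y)$. These are identities of maps out of $H\wedge H$.
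\item[(d)] $P^a$ multiplies the Thom class of a virtual bundle by its Chern class $c_a$.
\end{enumerate}
For $\car(F)\ne2$, see \cite[\S\S\,9, 12--14]{Vo1} and \cite[Thm.\;1.1 and \S\,5]{HKO}. Relation (b) is Milnor's relation. It holds because, modulo $\tau$ and $\rho$, the dual Steenrod algebra is exterior on the $\tau_i$ and polynomial on the $\xi_i$, with Milnor's coproduct, while $Q_i$ and $P^a$ are dual to $\tau_i$ and $\xi_1^a$.

For characteristic 2, let $\cO=\Z_2[2^{1/2^\infty}]$, let $K$ be its fraction field, and let $j$ be the inclusion of the generic point. Annala and Elmanto \cite{AE} prove that $H_\cO\to j_*H_K$ is an equivalence. That is,
\begin{equation}\label{ae}
H^{*,*}(\mathcal E)\cong H^{*,*}(\mathcal E_K)\quad\text{for every motivic spectrum $\mathcal E$ over $\cO$}.
\end{equation}
Apply this to $H$, to $H\wedge H$, and to Thom spectra over Grassmannians. The operations and properties (a)--(d) then extend uniquely from $K$ to $\cO$. We restrict them to $\mathbb F_2$, where $\tau$ and $\rho$ vanish, and extend scalars to $F$.

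By (c), all these operations preserve $J\wt H^{*,*}(\cZ)$. Iterating (b) gives
\begin{equation}\label{bp}
Q_0P^a\equiv\sum_{i\ge0}P^{a-2^i+1}Q_i.
\end{equation}

\newpara\label{cupi} For a motive $N$, put $D_2N=(N\otimes N)_{h\Sigma_2}$. Since $H^{*,0}(F)=\Z/2$, Tate motives have contractible automorphism spaces. Hence $D_2(N\{w\}[m])=(D_2N)\{2w\}[2m]$ canonically.

Let $\Lambda$ be an $E_\infty$-algebra in motives, not necessarily unital, and let $x:\wt M(\cZ)\to\Lambda\{w\}[m]$. The diagonal of $\cZ$ and the product of $\Lambda$ give
\begin{equation}\label{total}
\begin{split}
\Sq(x):\ \wt M(\cZ\wedge B\Sigma_{2+})&\lra D_2\wt M(\cZ)\\
&\xrightarrow{D_2x}(D_2\Lambda)\{2w\}[2m]\lra\Lambda\{2w\}[2m].
\end{split}
\end{equation}
Here $B\Sigma_2$ is the simplicial classifying space. Write $\Sq(x)=\sum_{j\ge0}\Sq_j(x)\epsilon^j$, where $\epsilon$ generates $H^1(B\Sigma_2,\Z/2)$. The $\Sq_j$ are the usual cup-$j$ squares in the $E_\infty$-algebra of cochains on $\cZ$ with coefficients in the $\Lambda\{w\}$ \cite{May}. In particular, $\Sq$ is additive, multiplicative, and natural in $\cZ$ and $\Lambda$, and $\Sq(\theta)=\theta\epsilon$ for the generator $\theta$ of $\wt H^{1,0}(S^1)$. Define
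\[
\sS(x)=\Sq_{m-1}(x):\wt M(\cZ)\lra\Lambda\{2w\}[m+1],
\]
with $\sS(x)=0$ for $m\le0$. Then $\sS$ commutes with simplicial suspension.

If $I$ is the fiber of an algebra map $\Lambda\to\Lambda'$, then $\sS$ also commutes with the connecting homomorphism. Indeed, that homomorphism is induced by the map of nonunital algebras $0\times_{\Lambda'}0\to I$, and cochains on $\cZ$ with coefficients in $0\times_{\Lambda'}0$ are cochains on $S^1\wedge\cZ$ with coefficients in $\Lambda'$.

\medskip
Up to powers of $\tau$, the following comparison is due to Brosnan and Joshua \cite{BJ}. To our knowledge, exact identities of this kind are due to Bachmann and Hopkins in characteristic 0, and to Carmeli and Feng for syntomic cohomology (see \cite{CF}). We give a proof that covers motivic cohomology in characteristic 2.

\begin{prop}\label{compare}
For $w\ge1$ and $x\in\wt H^{*,w}(\cZ)$, we have $\sS(x)=\beta P^w(x)$.
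\end{prop}
\begin{proof}
After suspending, $x$ has degree $2w+m$ with $m\ge1$. We may take $x$ to be the tautological class on the Eilenberg--Mac Lane space $\cK=K(\Z/2(w),2w+m)$. This space is compatible with field extensions \cite[\S\,2]{HKO}, so we may take $F$ prime.

Suppose $\car(F)\ne2$. The motive of $\cK$ is a direct sum of Tate motives (\cite{Vo3}, \cite[\S\,3]{HKO}). Its cohomology therefore has no $\tau$-torsion, and we may invert $\tau$. For $y$ of bidegree $(2k,k)$, Voevodsky's total square is
\[
\sum_i\bigl(P^i(y)v^{k-i}+\beta P^i(y)uv^{k-i-1}\bigr),
\]
where $u\in H^{1,1}$ and $v=\beta u$ are the generators for the geometric classifying space of $\Sigma_2=\mu_2$ \cite[\S\,9]{Vo1}. It is defined by the equivariant external square, and it restricts to $\Sq(y)$ on $B\Sigma_2$ (see \cite{BJ} and \cite[Example\;7.25]{BH}). This restriction sends $u$ to $\tau\epsilon$ and $v$ to $\epsilon\lambda$, where $\lambda=\tau\epsilon+\rho$.

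Let $t\in\wt H^{1,1}(\mathbb G_m)$ be the tautological class. Taking $y=\theta t$ gives $\Sq(t)=t\lambda$. Now take for $y$ the external product of $x$ with $m$ copies of $t$, and divide by $\lambda^m$. In Laurent series in $\epsilon^{-1}$ we obtain
\[
\Sq(x)=\sum_i\epsilon^{w+m-i}\bigl(\lambda^{w-i}P^i(x)+\tau\lambda^{w-i-1}\beta P^i(x)\bigr).
\]
The terms with $i<w$ are polynomials divisible by $\epsilon^{m+1}$. Those with $i>w$ have degree at most $m-2$. So the coefficient of $\epsilon^{m-1}$ comes from $i=w$, and equals $\beta P^w(x)$.

Now let $F=\mathbb F_2$. By \eqref{ae}, the operation $\sS$ is defined over $\cO$, and the identity holds for all pointed motivic spaces over $\cO$. It therefore suffices to lift $\cK$ and $x$ to $\cO$. Let $\gamma_*$ be the forgetful functor from framed motivic spaces, with left adjoint $\gamma^*$. For a scheme $S$, put
\[
\cK_S=\gamma_*\bigl((\Z/2)_S\otimes\gamma^*S^{2w+m,w}\bigr).
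\]
Both $\gamma_*$ and the constant sheaf $(\Z/2)_S$ commute with arbitrary base change, and the framed suspension spectrum of $(\Z/2)_S$ is $H_S$ \cite[Lemmas\;16, 20 and Cor.\;22]{Hoy}. So $\cK_S$ carries a class of bidegree $(2w+m,w)$, compatibly with base change. Over a perfect field, the framed suspension spectrum functor is fully faithful on grouplike objects \cite[Thm.\;3.5.14]{EHKSY}. Hence this class identifies $\cK_{\mathbb F_2}$ with $\cK$, and $\cK_\cO$ is the required lift.
\end{proof}

\begin{coro}\label{unstable}
Let $x\in\wt H^{*,w}(\cZ)$ with $w\ge0$. The classes $Q_0P^ax$ for $a>w$, and $Q_iQ_0P^wx$ for $i\ge0$, lie in $J\wt H^{*,*}(\cZ)$.
\end{coro}
\begin{proof}
Let $t'$ be the external product of $a-w$ copies of $t$. For weight reasons, $\Sq(t')\in t'J[\epsilon]$. So $Q_0P^a(x)t'=\sS(xt')$ lies in $J\wt H^{*,*}(\cZ)t'$, which proves the first claim. The second is clear for $i=0$. For $i\ge1$, put $a=w+2^{i-1}$. Then
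\[
Q_iQ_0P^wx\equiv Q_0P^aQ_{i-1}x+Q_{i-1}Q_0P^ax
\]
by \eqref{steenrod}. Both $x$ and $Q_{i-1}x$ have weight less than $a$, so the first claim applies.
\end{proof}

\section{Motivic cohomology of the \v Cech scheme}

\newpara\label{cech} Let $\cX$ be the simplicial scheme with terms $X,X^2,\dots$, and let $\wt\cX$ be the cofiber of $\cX_+\to S^0$. The motive $T=\wt M(\wt\cX)$ is the colimit of a sequence
\[
\one=T_0\to T_1\to\cdots,\qquad T_j/T_{j-1}=M(X^j)[j],
\]
and $M(X)\otimes T=0$. Put
\[
E=\wt H^{*,*}(\wt\cX),\qquad Z=\Ker(\beta:E\to E),\qquad G=E/JE.
\]
These groups vanish in negative weights. As $X$ has a point of degree 2, the reduced integral cohomology of $\wt\cX$ is killed by 2. Reduction modulo 2 therefore identifies it with $Z$, and
\begin{equation}\label{integral}
H^a\bigl(\cX,\Z_{(2)}(w)\bigr)\cong Z^{a+1,w}\qquad(a>w).
\end{equation}

Put $R_{a,w}=\Hom(\one(w)[a],T)$. By duality, no twist or shift of $M(X^j)$, $j\ge1$, has a nonzero map to $T$. Hence $R_{a,w}=\Hom(T(w)[a],T)$, and $R$ is a ring acting on $E$ and on $G$. The Steenrod operations act on $R$ through $H$. By \eqref{steenrod}(c), they satisfy the Cartan formula for the action of $R$ on $E$.

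For $0\le w\le D$ we have
\[
\Hom(\one\{w\}[1],T_1)=\Ker\bigl(\Ch_w(X)\to\Ch_w(\mathrm{Spec}\,F)\bigr).
\]
The class $h^{D-w}$ lies in this kernel. Let $y_w\in R_{2w+1,w}$ be its image, and put $r_i=y_{2^i-1}$ for $0\le i\le b$. The next lemma is a form of Voevodsky's vanishing theorem for Margolis homology \cite[\S\,3]{Vo2}; the notation $r_i$ is Vishik's \cite{Vis}.

\begin{lemma}\label{commute}
On $G$, the operator $Q_iy_w+y_wQ_i$ is the identity if $w=2^i-1$, and is zero otherwise. Moreover, $\beta y_0=1$ in $R$.
\end{lemma}
\begin{proof}
By the Cartan formula, the operator is multiplication by $Q_i(y_w)\in R_{2k,k}$, where $k=w-2^i+1$. The filtration of $T$ shows that $R_{2k,k}$ is a quotient of $\Hom(\one\{k\},\one)$, which is zero for $k\ne0$.

The Bockstein of $y_0$ is half the degree of the integral cycle $h^D$, so it equals 1. Now let $w=2^i-1$ with $i\ge1$. Choose a smooth linear section $Y\subseteq X$ of dimension $w$. Under Atiyah duality, its fundamental class is the Thom class of $-\mathcal T_Y$. Modulo 2,
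\[
c(-\mathcal T_Y)=(1+h)^{-2^i-1}=(1+h)^{-1}.
\]
So \eqref{steenrod}(d) gives $P^wy_w=y_0$. By \eqref{bp} and the vanishing just proved, $1=Q_0P^wy_w\equiv Q_iy_w$.
\end{proof}

\begin{prop}\label{eta}
We have $\Ker(\eta^n_\infty)\cong Z^{b+3,b}$ and $\Coker(\eta^n_\infty)\cong Z^{b+4,b}$.
\end{prop}
\begin{proof}
We begin as in \cite{KS00}. Let $\pi$ be the map from the \'etale to the Zariski site. The cone of $\Z_{(2)}(w)\to R\pi_*\pi^*\Z_{(2)}(w)$ lies in degrees $\ge w+2$, and its cohomology sheaf in degree $w+2$ is $\mathscr H^{w+1}(\Q_2/\Z_2(w))$. This is the Beilinson--Lichtenbaum theorem with Hilbert 90; see \cite[\S\,6]{Vo2}, and \cite[\S\,8]{GL} in characteristic 2. Since $X$ has a separable point, $\cX$ and $F$ have the same \'etale cohomology. In particular,
\begin{equation}\label{h90}
Z^{w+2,w}=H^{w+1}_{\et}\bigl(F,\Z_{(2)}(w)\bigr)=0.
\end{equation}

The projections $X^2\to X$ have rational generic fibers, so they induce isomorphisms on unramified cohomology \cite[Thm.\;8.6.1]{CHK}. These isomorphisms agree, since both are inverse to restriction to the diagonal. Thus $\cX$ and $X$ have the same unramified cohomology. Using \eqref{integral}, we get an exact sequence
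\[
\begin{split}
0\to Z^{b+3,b}\to H^n\bigl(F,\Q_2/\Z_2(b)\bigr)&\xrightarrow{\eta^n_\infty}H^n_{nr}\bigl(X,\Q_2/\Z_2(b)\bigr)\\
&\to Z^{b+4,b}\to H^{n+1}\bigl(F,\Q_2/\Z_2(b)\bigr).
\end{split}
\]
It remains to see that the last map, which is passage to \'etale cohomology, is zero. In characteristic 2 its target vanishes, because $\mathrm{cd}_2(F)\le1$.

Suppose $\car(F)\ne2$. We claim that $\tau=\rho y_0$ in $R$. A nondegenerate binary subform of $\vp$ cuts out a quadratic point $\mathrm{Spec}\,L\subset X$. Let $\mathcal L$ be its \v Cech scheme. The class $\tau+\rho y_0$ comes from a class in $\wt H_{0,-1}(\wt{\mathcal L})$ given by the same expression. That class is killed by $\beta$, so it lifts to integral homology, which again has exponent at most 2. But
\[
\wt H_{0,-1}(\wt{\mathcal L},\Z)=\Ker\bigl(N_{L/F}:(L^*)_{\mathrm{Gal}(L/F)}\to F^*\bigr)=0
\]
by Hilbert 90. This proves the claim.

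Let $z\in Z^{b+4,b}$ and put $x=y_0z$. Then $\beta x=z$ and $\beta(\tau x)=\rho y_0z+\tau z=0$. By \eqref{h90}, $\tau x=0$. So $x$, viewed in $H^{b+2,b}(\cX)$, vanishes in \'etale cohomology, where $\tau$ is invertible. The same then holds for its integral Bockstein, which corresponds to $z$.
\end{proof}

For $1\le w\le D$, consider the endomorphism
\[
\Phi=y_w\sS=y_wQ_0P^w
\]
of $E^{a,w}$. It induces an endomorphism of $G^{a,w}$.

\begin{prop}\label{critical}
\
\begin{enumerate}
\item $E^{*,w}=0$ for $w<b$.
\item For every $m$, the operation $Q_{b-1}\cdots Q_1$ induces an isomorphism
\[
Z^{b+1+m,b}\cong(G^{2d+m,d})^\Phi.
\]
\item If $d<w<2d$ and $w\le D$, then $(G^{*,w})^\Phi=0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $0\le w\le b$, and suppose that $E$ vanishes in weights less than $w$. Then $E^{*,w}=G^{*,w}$. Take $x\in Z^{*,w}$, and put $x_j=Q_j\cdots Q_1x\in G$, with $x_0=x$. For $1\le j\le b$, we have $r_jx=0$ for weight reasons. Lemma \ref{commute} then gives $r_jx_{j-1}=0$ and
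\begin{equation}\label{recover}
r_jx_j=x_{j-1}.
\end{equation}
The class $x_{b-1}$ has weight $d+w-b$ and is killed by $Q_0,\dots,Q_{b-1}$. So \eqref{bp} gives
\begin{equation}\label{top}
Q_0P^dx_{b-1}=x_b.
\end{equation}
If $w<b$, then $x_b=0$ by Corollary \ref{unstable}, and $x=0$ by \eqref{recover}. Thus $Z^{*,w}=0$, and $\beta^2=0$ forces $E^{*,w}=0$. This proves (1) by induction.

For $w=b$, the same two identities show that $x\mapsto x_{b-1}$ is injective and takes values fixed by $\Phi$. Conversely, let $\mu\in G^{2d+m,d}$ satisfy $\mu=r_bQ_0P^d\mu$. For $i<b$, the operation $Q_i$ commutes with $r_b$, so $Q_i\mu=0$ by Corollary \ref{unstable}. By Lemma \ref{commute}, the class $x=r_1\cdots r_{b-1}\mu$ satisfies $Q_0x=0$ and $x_{b-1}=\mu$. This proves (2).

In (3), $y_w$ commutes with $Q_0,\dots,Q_b$, so all of these kill a fixed class $\mu$. Hence $\mu=Q_b\cdots Q_1r_1\cdots r_b\mu$. But $r_1\cdots r_b\mu$ has weight $w-2d+b<b$, so it is zero by (1).
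\end{proof}

\section{Comparison with rational cycles}

In this section we fix $w$ with $1\le w\le D$.

\newpara\label{tstructure} Let $\sC$ be the additive category of finite sums of motives $M(X^j)\{i\}$, with $j\ge0$ and $i\in\Z$. Let $\sD$ be the localizing subcategory that it generates. Objects $P,P'$ of $\sC$ are compact, and $\Hom(P,P'[k])=0$ for $k>0$. Therefore $\sD$ has a $t$-structure with the following properties \cite[\S\,4.5]{Bon}:
\begin{itemize}
\item $\sD_{\ge0}$ is generated by $\sC$ under colimits and extensions;
\item the heart is the category of additive presheaves on $\sC$;
\item the $k$-th homotopy object of $N$ is $P\mapsto\Hom(P[k],N)$.
\end{itemize}
Since $\sC$ is closed under tensor products, $\sD_{\ge j}\otimes\sD_{\ge k}\subseteq\sD_{\ge j+k}$. Hence $D_2(\sD_{\ge j})\subseteq\sD_{\ge2j}$. Also
\begin{equation}\label{orthogonal}
T/T_{j-1}\in\sD_{\ge j},\qquad\Hom(T_{j-1},\sD_{\ge j})=0.
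\end{equation}

Let $A$ be the object of the heart that sends $P$ to the image of $\Hom(P,\one)$ in $\Hom(\ov P,\one)$. Its values are the groups of rational cycles. External products make it a commutative algebra in the heart. So $\one\to A$ is a map of $E_\infty$-algebras, and its fiber $I$ is a nonunital $E_\infty$-algebra in $\sD_{\ge0}$. For $P\in\sC$, the group $\Hom(P,I)$ consists of the elements of $\Hom(P,\one)$ that vanish over the separable closure.

For $\Lambda=I,\one,A$, put $\Lambda^m_w=\Hom(T,\Lambda\{w\}[m])$. Then $\one^m_w=E^{2w+m,w}$, and the filtration of $T$ identifies $A^m_w$ with the group of \eqref{complex}. Apply $\sS$ and then precompose with $y_w:T\{w\}[1]\to T$. This defines an endomorphism $\Phi$ of $\Lambda^m_w$. By \eqref{cupi}, it commutes with the maps in the exact sequence
\begin{equation}\label{les}
I^m_w\lra E^{2w+m,w}\lra A^m_w\lra I^{m+1}_w.
\end{equation}

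\begin{lemma}\label{identify}
On $A^2_w$ and $A^3_w$, this endomorphism is given by \eqref{formula}.
\end{lemma}
\begin{proof}
The cochains on $\cX$ with coefficients in the $A\{i\}$ form the totalization of the cosimplicial commutative ring of rational cycles. So their cup-$j$ squares are given by Steenrod's formulas. A cocycle on $X^m$ has cosimplicial degree $m-1$. As $\sS$ commutes with suspension, it sends this cocycle to its cup-$(m-2)$ square, which is the integrand in \eqref{formula}.

It remains to show that $y_w$ acts as $\int$. By \eqref{orthogonal}, the map $T_0\{w\}[1]\to T_1$ defining $y_w$ extends to compatible lifts $T_j\{w\}[1]\to T_{j+1}$ of $y_w$. These induce a chain map
\[
f_j:M(X^j)\{w\}\lra M(X^{j+1}),\qquad f_0=h^{D-w},
\]
which computes the action on cohomology with coefficients in $A$. Any two chain maps with this $f_0$ are homotopic, because the augmented complex $\Hom(M(X^j)\{w\},M(X^\bullet))$ is exact for $j\ge1$. One such map is $f_0\otimes\mathrm{id}$, and pullback along it is $\int$.
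\end{proof}

\begin{prop}\label{nilpotent}
For $m\ge1$, every $x\in I^m_w$ is killed by a power of $\Phi$.
\end{prop}
\begin{proof}
Say that $x$ is \emph{carried by} a map $g:N\to I$ in $\sD$ if it factors as
\[
T\lra N\{w\}[m]\xrightarrow{\ g\ }I\{w\}[m].
\]
In that case \eqref{total} shows that $\sS(x)$ factors through $(D_2N)\{2w\}[m+1]$. Precomposing with $y_w$, we find that $\Phi(x)$ is carried by
\begin{equation}\label{double}
D_2N\xrightarrow{D_2g}D_2I\lra I.
\end{equation}

By \eqref{orthogonal}, $x$ vanishes on $T_{m-1}$. So it is carried by some $g:N\to I$ with $N\{w\}[m]=T/T_{m-1}$. The bottom layer of the filtration gives a map $P=M(X^m)\{-w\}\to N$ with cofiber in $\sD_{\ge1}$. The restriction of $g$ to $P$ is a class $c\in\Ch^w(X^m)$ that vanishes on $\ov X^m$.

Both maps in $P\otimes P\to N\otimes N\to D_2N$ have cofiber in $\sD_{\ge1}$, and \eqref{double} restricts to $c\times c$ on $P\otimes P$. By induction, $\Phi^k(x)$ is carried by a map $D_2^kN\to I$ whose restriction to $P^{\otimes2^k}$ is $c^{\times2^k}$. Moreover, the cofiber $N'$ of $P^{\otimes2^k}\to D_2^kN$ lies in $\sD_{\ge1}$. By Lemma \ref{smash}, we can choose $k$ with $c^{\times2^k}=0$. Then $\Phi^k(x)$ is carried by a map $N'\to I$.

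It follows that $\Phi^{k+l}(x)$ is carried by a map from $D_2^lN'\in\sD_{\ge2^l}$. By \eqref{orthogonal}, it vanishes on $T_{2w+m}$ for large $l$. For every $j$, the mapping spectrum from $M(X^j)$ to $I\{w\}$ has homotopy only in degrees $0,\dots,2w$, by \eqref{motivic}. Hence $\Hom(T/T_{2w+m},I\{w\}[m])=0$, and $\Phi^{k+l}(x)=0$.
\end{proof}

\begin{thm}\label{fixed}
For $m\ge1$, there is an isomorphism $(G^{2w+m,w})^\Phi\cong(A^m_w)^\Phi$.
\end{thm}
\begin{proof}
Let $\alpha\in H^{a,k}(F)$ with $k\ge1$ and $a\le k$. A multiple of $\alpha$ in $E^{2w+m,w}$ factors through $\one\{w-k\}[m+2k-a]\in\sD_{\ge m+1}$. Since $A\{w\}[m]\in\sD_{\le m}$, this multiple maps to zero in $A^m_w$. So \eqref{les} induces a map $G^{2w+m,w}\to A^m_w$ commuting with $\Phi$.

Its kernel is a quotient of $I^m_w$, and its cokernel embeds in $I^{m+1}_w$. By Proposition \ref{nilpotent}, $1-\Phi$ is bijective on both. The snake lemma gives the result.
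\end{proof}

\section{Forms of dimension greater than $2^{n-1}$}\label{sec6}

\begin{proof}[Proof of Theorem \ref{B}]
Propositions \ref{eta} and \ref{critical}(2), together with Theorem \ref{fixed}, give
\[
\Ker(\eta^n_\infty)\cong(A^2_d)^\Phi,\qquad\Coker(\eta^n_\infty)\cong(A^3_d)^\Phi.
\]
Assertions (1) and (2) now follow from Proposition \ref{compute}. In characteristic 2, \cite[Lemma\;4.3]{HS} gives $\Ker(\eta^n_r)=\Ker(\eta^n_\infty)$ and an exact sequence
\[
0\lra\Ker(\eta^n_\infty)\lra\Coker(\eta^n_r)\lra\Coker(\eta^n_\infty)\lra0.
\]
By (2), one of the outer groups is zero. This proves (3).
\end{proof}

From now on $n\ge3$ and $s=2^{n-3}$. Thus $2^{n-1}=4s$ and $3\cdot2^{n-2}=6s$. We need two facts about nondegenerate forms, valid in every characteristic. The first is a consequence of Hoffmann's separation theorem \cite[\S\,26]{EKM}: if $\psi$ is anisotropic and $4s<\dim\psi\le8s$, then $i_1(\psi)\le\dim\psi-4s$. The second is that a form of degree $n-1$ lies in $I^{n-1}_q(F)$ \cite[Thm.\;40.10]{EKM}.

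\begin{thm}\label{vanish}
Suppose that $\dim\vp\ge6s$ and $\eta^n_\infty$ is not onto. Then $\dim\vp=6s$, $\vp\in I^{n-1}_q(F)$, and $\Coker(\eta^n_\infty)\cong\Z/2$.
\end{thm}
\begin{proof}
By Theorem \ref{B}, $\dim\vp\le8s$, and $V'$ has a nonzero element not involving $\sigma_0$. Let $z$ be any such element, and let $\sigma_i$ occur in it. Restricting $\delta z$ to the generic point of the first factor shows that $z$ is $F(X)$-rational.

Let $F=F_0\subset F_1=F(X)\subset\cdots$ be the generic splitting tower of $\vp$. Choose $k$ such that
\[
j:=i_W(\vp_{F_k})\le i<i_W(\vp_{F_{k+1}}).
\]
Both $z$ and $\ell_i$ are rational over $F_{k+1}$. Viewed as a correspondence, $z$ sends $\ell_i$ to $\ell_{e+i}$; here we use $i<e+i\le D/2$. Hence $i_W(\vp_{F_{k+1}})>e+i$. So the anisotropic part $\psi$ of $\vp_{F_k}$ satisfies
\[
\dim\psi=\dim\vp-2j,\qquad i_1(\psi)\ge\dim\vp-4s+i-j.
\]
If $\dim\psi>4s$, Hoffmann's bound gives $i+j\le0$, which contradicts $i\ge1$. Thus $\dim\psi\le4s$, and
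\[
2s\le\dim\vp-4s+i-j\le i_1(\psi)\le\tfrac12\dim\psi\le2s.
\]
Equality holds throughout. Hence $\dim\vp=6s$, $i=j=s$, and $\psi$ is a $4s$-dimensional form that becomes hyperbolic over its own function field. So $\vp$ has degree $n-1$. We have also shown that $z=\sigma_s$, so $V'/V''$ has order 2.
\end{proof}

\section{Nonconstant classes for forms of Albert type}

In this section, $\vp\in I^{n-1}_q(F)$ is anisotropic of dimension $6s$. Then $D=6s-2$, $d=4s-1$, $e=2s-1$, and
\[
\sigma_s=h^s\times\ell_{3s-1}+\ell_{3s-1}\times h^s.
\]
We repeatedly use that every $F(X)$-rational cycle on $\ov X^m$ is the restriction of a rational cycle on $\ov X^{m+1}$ to the generic point of the first factor.

\newpara\label{gap} By the Hauptsatz and Vishik's gap theorem (see \cite{Kar}), a nonzero anisotropic form in $I^{n-1}_q$ of dimension less than $6s$ has dimension $4s$. The case of characteristic 2 follows from that of characteristic 0 by lifting to a Cohen ring. Indeed, Pfister forms lift, nonsingular forms over that ring are determined by their reductions \cite[Ch.\;V]{Bae}, and a lift of an anisotropic form is anisotropic over the fraction field.

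Since $6s$ is not a power of 2, $\vp_{F(X)}$ is not hyperbolic. So its anisotropic part $\psi$ has dimension $4s$ and is similar to a Pfister form. In particular,
\begin{equation}\label{index}
\ell_i\text{ is $F(X)$-rational}\iff i<s.
\end{equation}

\begin{lemma}\label{generic}
The class $\sigma_s$ is $F(X)$-rational.
\end{lemma}
\begin{proof}
Let $Y$ be the quadric of $\psi$ over $F(X)$. Its class $\ell_{2s-1}$ is rational over the function field of $Y$. Lifting and removing elementary terms gives a rational class $1\times\ell_{2s-1}+a\,\ell_{2s-1}\times1$ on $\ov Y^2$. Restriction to the diagonal forces $a=1$. The inclusion of the summand $M(Y)\{s\}$ in $M(X_{F(X)})$ sends $h^i$ to $h^{i+s}$ and $\ell_i$ to $\ell_{i+s}$, for compatible choices of the middle classes \cite[\S\,72]{EKM}. Applying it to both factors gives $\sigma_s$.
\end{proof}

\begin{prop}\label{nonrational}
The class $\sigma_s$ does not lie in $V''$.
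\end{prop}
\begin{proof}
The class $\sigma_s+\sigma_0$ restricts to $\ell_{2s-1}$ at the generic point of the first factor. By \eqref{index}, it is not rational. Suppose that $\sigma_s$ is rational. Then so is
\[
p=\sum_{k=0}^{2s-1}(h^k\times h^{2s-1-k})\,\sigma_s=\sum_{i=s}^{3s-1}(h^i\times\ell_i+\ell_i\times h^i).
\]
The correspondence $(\mathrm{id}-p)\circ(\mathrm{id}-p)$ fixes $h^i$ and $\ell_i$ for $i<s$, and kills the other basis elements. (The square takes care of a possible nonzero value of $\ell_{3s-1}^2$.)

Lift the $F(X)$-rational class $\ell_{s-1}$ to a rational class on $\ov X^2$ of codimension $w=5s-1$. Apply the correspondence above to both factors. For dimension reasons the result is $1\times\ell_{s-1}+a\,\ell_{s-1}\times1$, and restriction to the diagonal forces $a=1$. By Proposition \ref{compute}(1), $(A^2_w)^\Phi\ne0$. Since $d<w<2d$ and $w\le D$, this contradicts Theorem \ref{fixed} and Proposition \ref{critical}(3).
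\end{proof}

\begin{thm}\label{albert}
If $\vp\in I^{n-1}_q(F)$ is anisotropic of dimension $3\cdot2^{n-2}$, then $\Coker(\eta^n_\infty)\cong\Z/2$.
\end{thm}
\begin{proof}
By Theorems \ref{B} and \ref{vanish} and Proposition \ref{nonrational}, it suffices to prove that $\delta\sigma_s$ is rational. Using Lemma \ref{generic}, lift $\sigma_s$ to a rational class $c\in\Ch^d(\ov X^3)$, and remove its elementary terms. Each basis element in $c$ is then a permutation of
\[
h^a\times h^{a'}\times\ell_{2s-1+a+a'},\qquad a+a'\le s.
\]
Suppose $a,a'<s$ for one of them. Multiply $c$ by $\ell_a$ and $\ell_{a'}$ in the corresponding factors, and push forward to the remaining factor. This shows that $\ell_{2s-1+a+a'}$ is $F(X)$-rational, contrary to \eqref{index}. So $\{a,a'\}=\{0,s\}$ in every term, and
\[
c=(\sigma_s)_{23}+f_{13}+g_{12},
\]
where $f$ and $g$ are combinations of $h^s\times\ell_{3s-1}$ and $\ell_{3s-1}\times h^s$.

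Let $\Delta$ be the diagonal of $X$. Pulling $c$ back along $(x,y)\mapsto(x,x,y)$ and $(x,y)\mapsto(x,y,x)$ gives the rational classes
\[
\sigma_s+f+\Delta^*g\times1\qquad\text{and}\qquad\sigma_s+g+\Delta^*f\times1.
\]
Restricting to the generic point of the second factor shows that $\Delta^*f$ and $\Delta^*g$ are $F(X)$-rational. They are multiples of $\ell_{2s-1}$, so they vanish by \eqref{index}. Therefore $f,g\in\{0,\sigma_s\}$, and both $\sigma_s+f$ and $\sigma_s+g$ are rational. Proposition \ref{nonrational} now forces $f=g=\sigma_s$. Thus $c=\delta\sigma_s$.
\end{proof}

Theorems \ref{vanish} and \ref{albert} together prove Theorem \ref{A}.

\end{document}
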